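# Non-Universal Tails of Velocity-Difference Distributions in Burgers Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady one-dimensional Burgers turbulence driven by a Gaussian force that is white in time and differentiable in space. Without any closure, we determine the exponent of the left tail of the scale-invariant velocity-difference distribution. It is the same in periodic and infinite systems, but it is not universal. For the force spectrum $k^{-3-2h}$ it equals $7/2$ if $h>2$, and it is given by a persistence exponent if $0<h<2$, $h\ne1$. For the spectrum $k^{-4}$ it lies between $15/4$ and $4$.

**1.** *Introduction.* We consider entropy solutions of the randomly forced inviscid Burgers equation,

$$u_t+uu_x=f,\qquad \langle f(x,t)f(x',t')\rangle=\kappa(x-x')\delta(t-t'),\tag{1}$$

where $f$ is a centered Gaussian field and $\kappa_2=-\kappa''(0)$ is finite. As the separation $y$ tends to zero, $\Delta u/y$ converges almost surely to the velocity gradient $\xi$. The probability density function (PDF) $w$ of this limit is the scale-invariant velocity-difference PDF. We seek the exponent $\alpha$ of its left tail.

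The method of dissipative anomalies gave $5/2\le\alpha\le3$ [1]. E, Khanin, Mazel and Sinai [2] predicted $\alpha=7/2$ from the geometry of preshocks. This value was supported by an analysis of the master equation for piecewise smooth solutions [3] and by Lagrangian calculations and simulations [4]; see the review [5]. Kraichnan [6] noted that specially constructed non-Gaussian forces can give other values.

Boldyrev, Linde and Polyakov [7] proposed that the PDF is not unique. In their picture an infinite system has $\alpha\le3$, while a finite one admits a steeper tail. Their closure gives $\alpha=2b+1$, where the anomaly $b\approx1.19$ was fitted to simulations.

In this paper we prove that the tail does not depend on the size of the system, but does depend on the smoothness of the force. On the line we take $\kappa(y)=\int_0^\infty k^2s(k)\cos ky\,dk$. On the circle of length $2\pi$ we take the corresponding sum over integers $k\ge1$. The function $s\ge0$ is continuous, integrable, and of one of two types:

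- **(a)** $s>0$ on $[1,\infty)$, and $s(k)=s_\infty k^{-5-2h}$ for large $k$, with $0<h<2$, $h\neq1$.
- **(b)** $s>0$ on $[1,4]$, and $s(k)\le Ck^{-5-2h}$ for some $h>2$. This includes the force simulated in [7].

A *steady state* is a solution that is stationary in $x$ and $t$ jointly with the force and independent of the future force. We also require finite $\langle|u|\rangle$ and finite mean total variation per unit length. We show that such states exist in both geometries.

For $h<1$, let $I(a)$ be two-sided fractional Brownian motion of Hurst index $h$, integrated twice from $0$. For $1<h<2$, take the index $h-1$ and integrate three times. Define the persistence exponent

$$\theta(h)=-\lim_{\tau\to\infty}\tau^{-1}\log P\big(I(a)\ge0\text{ for }1\le|a|\le e^\tau\big).\tag{2}$$

Our result is the following. *The limit (2) exists. In every steady state, on the circle or on the line, $\xi$ has a continuous density, and as $z\to+\infty$,*

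$$w(-z)=z^{-\alpha+o(1)},\qquad \alpha=3+\gamma,\qquad 
\gamma=\begin{cases}\theta(h)/h,&0<h<1,\\ (\theta(h)+h-1)/h,&1<h<2,\\ 1/2,&\text{case (b)}.\end{cases}\tag{3}$$

*With $H=\min(h,2-h)$,*

$$\theta\le H,\qquad \theta>\tfrac12H\ \text{ if }H<\tfrac67,\qquad \theta\ge\tfrac14\sqrt{3H(2-H)}\ \text{ if }H\ge\tfrac12.\tag{4}$$

*In particular, $7/2<\alpha\le4$ for $0<h<6/7$ and for $8/7<h<2$.*

Case (b) confirms the prediction of [2] and locates the threshold at $h=2$. The new exponents are those of case (a).

The idea is as follows. A gradient of order $-z$ requires the action to have a soft mode of stiffness $1/z$, which costs a factor $z^{-2}$. The trajectory must also remain a global minimizer. For a rough force this imposes a condition at every scale between $z^{-1/h}$ and $1$, which is a persistence problem. Sinai [8] first connected Burgers turbulence with persistence, in the unforced problem with Brownian data.

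Section 2 describes the statistics along minimizers, section 3 derives (3), and section 4 proves (2) and (4).

**2.** *Statistics along minimizers.* We choose the unit of time so that $\kappa_2=1$, and write $f=\partial_t\partial_xV$. The potential $V$ is Brownian in $t$ and has spatial spectrum $s$. Integrals such as $\int V(X(t),dt)$ are defined by integration by parts. Below, $C$ and $c$ are positive constants and $\|\cdot\|$ is the $H^1$ norm in time. We set $\delta(y)=\min(1,|y|)$ on the line and $\delta(y)=\min(1,\operatorname{dist}(y,2\pi\mathbb Z))$ on the circle.

*The noise.* Take a time interval of length $T\ge1$ and count $V$ from its initial value. Split $V$ into independent octaves $V_j$, with $2^j\le k<2^{j+1}$ for $j\ge1$ and $k<2$ for $j=0$. Put

$$\zeta_j=\sup_{y,t}\max_{1\le p\le4}\frac{2^{(2+h-p)j}\,|\partial_y^pV_j|}{\sqrt T\,\log(e+2^j|y|)}.$$

Rescaling and Borell's inequality give $P(\zeta_j>x)\le Ce^{-cx^2}$, uniformly in $j$ and $T$. Expand

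$$U\equiv V(y,t)-V(0,t)-yV_y(0,t)=\tfrac12y^2B+M,\qquad M=\tfrac16y^3B_3+N.$$

Here $B=V_{yy}(0,t)$ is a standard Brownian motion, $B_3=V_{yyy}(0,t)$ for $h>1$, and $B_3=0$ for $h<1$. In case (a), with $i(y)=\log_2(1/|y|)$, Taylor's formula gives

$$|\partial_y^pN_j|\le C\sqrt T\,\zeta_j\,|y|^{2+h-p}\,2^{-c|j-i(y)|},\qquad |y|\le1,\quad p=0,1,2.\tag{5}$$

In case (b) the same holds with $2$ in place of $h$ and $2^{-cj}$ as the last factor. From now on *we put $h=2$ in case (b)*. With probability at least $1-Ce^{-cT^2}$, all $\zeta_j\le T+j$, and then

$$|B|+|B_3|\le CT^2,\quad |U_y|\le CT^2\delta(y)\log(e+|y|),\quad |N_{yy}|\le CT^2|y|^h\log\frac e{|y|},\tag{6}$$

the last for $|y|\le1$.

Let $h'=3h/4$ for $h<1$ and $h'=1$ otherwise. Then $2h'\ge h$, with equality only in case (b). If $|M_{yy}|\le K|y|^{h'}$ on $[-1,1]$, integration by parts gives, for paths in that interval,

$$\Big|\int M(\eta_1,dt)-\int M(\eta_2,dt)\Big|\le CTK(\|\eta_1\|+\|\eta_2\|)^{1+h'}\|\eta_1-\eta_2\|.\tag{7}$$

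The regression coefficient of $U$ on $B$ is $g(y)=\kappa(0)-\kappa(y)\ge0$, and $g''-1=O(|y|^{2h'})$. Given $B$, we may therefore write

$$U=U'+g\,(B-B'),\qquad N=N'+(g-\tfrac12y^2)(B-B'),\qquad B_3=B_3',\tag{8}$$

where primes refer to a copy $V'$ of $V$ that is independent of $B$.

We also use deterministic shifts of the noise. Let $G_j(y)$ be the average of $(1-\cos ky)^2$ over the wavenumbers in $[2^j,2^{j+1})$. For $p_j\ge0$, the function $F=\sum_jp_j2^{-(2+h)j}G_j$ obeys

$$F\ge cp_0\,\delta(y)^4,\qquad F\ge cp_j|y|^{2+h}\ \text{ for }2^{-j-1}\le|y|\le2^{-j}.\tag{9}$$

Adding $F(y)dt$ to $U$ leaves $B$ unchanged. The squared Cameron–Martin norm of this shift is $\sigma^2\le CT\sum p_j^2$; in case (b) we use only $p_0$. A shift of norm $\sigma$ changes the probability $P$ of any event to a value $\tilde P$ with [9]

$$\Big|\sqrt{-\log\tilde P}-\sqrt{-\log P}\,\Big|\le\sigma/\sqrt2.\tag{10}$$

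*Minimizers.* The solution is $u=\Psi_x$, where

$$\Psi(x,0)=\min_{X(0)=x}\Big[\Psi(X(-T),-T)+\int_{-T}^0\tfrac12\dot X^2dt+V(X,dt)\Big].\tag{11}$$

The minimum exists because $\Psi$ grows at most linearly, by the ergodic theorem. Minimizers extend backward to $t=-\infty$ and solve $\dot X=v$, $dv=V_x(X,dt)$. Since $V_{xx}$ is Hölder continuous in mean square, this system generates a flow of $C^1$ diffeomorphisms [10].

Every pathwise solution is a trajectory of this flow, by the argument of [11]. Indeed, integration by parts shows that two solutions with the same data differ by $O(\tau^{5/4})$ after a time $\tau$. So if we carry the point $(X(t),v(t))$ to a fixed final time by the flow, the result has zero derivative in $t$.

Consequently, as in [2], distinct minimizers cannot meet before their final time. Over short times the derivative of the flow is close to the identity. Non-crossing in the past therefore bounds $u_x$ locally from above. Non-crossing in both directions makes $u(\cdot,-T)$ locally Lipschitz on the set $\mathcal M$ of points whose minimizers continue to time $0$.

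Let $X$ be the minimizer ending at $(0,0)$. The potential and the profile seen from it are

$$\hat V(y,t)=\int^tV(X(r)+y,dr),\qquad \Phi_t(y)=\Psi(X+y,t)-\Psi(X,t)-y\dot X.$$

From now on $U,B,M,N$ refer to $\hat V$. Replacing $X$ by $X+\eta$, with $\eta(0)=0$, changes the action by

$$A[\eta]=\Phi_{-T}(\eta(-T))+\int_{-T}^0\tfrac12\dot\eta^2dt+U(\eta,dt).\tag{12}$$

Let $S$ be the event that $A[\eta]\ge0$ for all such $\eta$. Let $\varphi$ solve $d\dot\varphi=\varphi\,dB$, with $\xi_t=\dot\varphi/\varphi$ equal to $\Phi_{-T}''(0)$ at $t=-T$. Thus $d\xi_t=-\xi_t^2dt+dB$. Put $J=\varphi(0)/\varphi(-T)$. We claim that $\xi=\xi_0$ and that, for every nonnegative functional $O$ of $\Phi_{-T}$ and $\hat V$,

$$\langle O\rangle=E[\,O\,J\,1_S\,].\tag{13}$$

Brackets and "Prob" refer to the steady state. Under $E$ and $P$, the data up to time $-T$ are those seen from the minimizer ending at $(0,-T)$, and $\hat V$ on $[-T,0]$ is an independent copy of $V$.

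To prove (13), we pass to Lagrangian coordinates, as in [4]. The map from $\mathcal M$ to positions at time $0$ is monotone, onto, and locally Lipschitz. By the chain rule, almost everywhere its derivative is $J$ and the final gradient is $\xi_0$. The area formula and homogeneity then turn the average over final points into an average over initial points with weight $J1_S$. The characteristic from a fixed initial point is adapted, so by Lévy's characterization the potential seen from it is an independent copy of $V$.

On $S$ we have $\varphi>0$ on $[-T,0)$ and $J\le(1+\xi_{-T}^+)R_T$. Here $R_T$ is the norm of the transfer matrix for $\varphi$, and $ER_T^2\le e^{CT}$. By (13) and the Schwarz inequality, (6) fails with probability at most $Ce^{-cT^2}$ in the steady state as well. Each unit interval independently contains a pair of conjugate points with positive probability, so

$$\langle\varphi(-T)/\varphi(0)\rangle\le P(S)\le Ce^{-cT}.\tag{14}$$

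The second variation of (12) is

$$Q(\chi)=\xi_{-T}\chi(-T)^2+\int\dot\chi^2dt+\chi^2dB=\xi_0\chi(0)^2+\int(\dot\chi-\xi_t\chi)^2dt.\tag{15}$$

*Existence of steady states.* Formula (13) also applies to the solution started from rest. By (15), $\xi_0\le1+\int_{-1}^0(1+t)^2dB$. Hence $m(t)=\langle\xi^+\rangle$ obeys $m(t+1)^2\le C(1+m(t))$ and stays bounded. The singular part of $u_x$ is negative, so the mean total variation per unit length is $2m$.

As in [12], the energy is controlled through the mean of $\Psi$:

$$\tfrac12\int_0^t\langle u^2\rangle\,dt'=-\langle\Psi\rangle\le-\langle\hat V(0,t)\rangle\le\log E\big[R_te^{-\hat V(0,t)}\big]\le Ct.$$

The time-averaged laws of $\Psi(x)-\Psi(0)$ are therefore tight for locally uniform convergence. By the maximal ergodic inequality, $\sup_x|\Psi(x)-\Psi(0)|/|x|$ is also tight. The evolution (11) is continuous on sets where this supremum is bounded, so the Krylov–Bogoliubov argument gives a steady state.

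*Regularity of the profile.* We next show that almost surely there are finite $K$ and $q$, with $q=0$ for $h<1$, such that

$$\big|\Phi_0(y)-\tfrac12\xi y^2-qy^3\big|\le K|y|^{2+h}\log^C\frac e{|y|}\quad(|y|\le1),\qquad \Phi_0(y)\ge-K\int_0^{|y|}\delta.\tag{16}$$

The second bound follows from the first and from linear growth.

For the first, let $y$ be small, put $n=\lceil\log^2|y|\rceil$, and normalize $\varphi(0)=1$. Let $\Pi$ denote powers of $n$ times random constants. By the Borel–Cantelli lemma, (6) holds on $[-n,0]$ for all large $n$. The function $r=\xi_t-B$ obeys $\dot r=-(r+B)^2$, so it decreases and falls below $2\sup|B|+4$ within a unit time. Thus $|\xi_t|\le\Pi$ on $[-n,0]$. Together with (14), this shows that $\varphi$ and $\dot\varphi$ decay exponentially in the past.

Let $X+\eta$ be the minimizer ending at $y$. At fixed $t$, $\eta$ is a nondecreasing function of $y$ with stationary increments and mean $y$. The maximal ergodic inequality gives $\mathrm{Prob}(\sup_y|\eta(t)/y|>x)\le2/x$. Hence $|\eta|\le\Pi|y|$ on a time grid of step $n^{-3}$. Between grid points $\eta$ minimizes $\int\frac12\dot\eta^2dt+U(\eta,dt)$, and $|U_y|\le Cn^2|y|$. Comparison with a straight segment gives $\|\eta\|\le\Pi|y|$.

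The Wronskian $W=\varphi\dot\eta-\dot\varphi\eta$ obeys $dW=\varphi M_y(\eta,dt)$. It is $O(y^{10})$ at some time in $[-n,-n+1]$, and $W(0)=\Phi_0'(y)-\xi y$ for almost every $y$. By (6) and integration by parts, $N$ contributes at most $\Pi|y|^{1+h}$ to $W$. This proves (16) for $h<1$.

For $h>1$ the same estimate gives $\sup|W|\le\Pi y^2$, and it remains to evaluate $\frac12\int\varphi\eta^2dB_3$. The function

$$D=\varphi(\eta-y\varphi)=-\varphi^2\int_t^0W\varphi^{-2}dt'$$

obeys $\dot D=2\xi_tD+W$. Its total variation is thus at most $\Pi(1+\Gamma_n)y^2$, where $\Gamma_n=\iint_{-n<r<t<0}\varphi(r)^2\varphi(t)^{-2}dr\,dt$. Since $\varphi\eta^2=y^2\varphi^3+D(\eta+y\varphi)$, we obtain (16) with $q=\frac16\int_{-\infty}^0\varphi^3dB_3$, provided that $\Gamma_n\le\Pi$.

To bound $\Gamma_n$, add $\epsilon g(y)dt$ to $U$ on $[-n,0]$. This preserves $S$ and adds the drift $\epsilon$ to $B$. The ratio $v$ of the new $\varphi$ to the old obeys $\frac d{dt}(\varphi^2\dot v)=\epsilon\varphi^2v$, so $J$ is multiplied by at least $1+\epsilon\Gamma_n$. Girsanov's formula and (13) give

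$$\big\langle(1+\epsilon\Gamma_n)\,e^{-\epsilon B(0)-\epsilon^2n/2}\big\rangle\le1.$$

With $\epsilon=n^{-2}$, the mean of $\Gamma_n$ on the event (6) is at most $Cn^2$. The Borel–Cantelli lemma completes the proof of (16).

**3.** *Velocity-difference PDF.* We first prove

$$\mathrm{Prob}(\xi<-z)=z^{-2-\gamma+o(1)}.\tag{17}$$

Put $\ell=\log z$, $\rho=2^{-\sqrt\ell}$ and $\varepsilon=2^{-\ell^{1/4}}$. In this section $\Pi$ denotes powers of $\ell$.

*The soft mode.* Assume case (a). Let $\psi\ge0$ be a deterministic function on an interval of length at most $\Pi$, with $\sup\psi+\|\psi\|\le\Pi$ and $\int\psi^{4+2h}\ge1/\Pi$. Put $Z_j(a)=\int N_j'(a\psi,dt)$ and $Z=\sum_{j\ge1}Z_j$. Then, uniformly in $\psi$ and for either sign,

$$P\big(Z(a)\ge-\varepsilon|a|^{2+h}\ \text{ for }\rho^{\pm1}z^{-1/h}\le|a|\le\rho\big)=z^{-\theta/h+o(1)}.\tag{18}$$

To see this, replace $\sum_{j\ge1}N_j'$ by the Taylor remainder of the field whose spectrum is $s_\infty k^{-5-2h}$ for all $k>0$. By self-similarity, $Z$ then has exactly the law of $\mathrm{const}\,(\int\psi^{4+2h})^{1/2}I$.

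On the line, this replacement changes only finite wavenumbers. On the circle we first cut off low wavenumbers smoothly. Poisson summation then shows that the periodic and non-periodic covariances differ by a function that is smooth for $|y|<2\pi$. Multiply this function by a cutoff equal to $1$ on $[-2,2]$, and split its Fourier transform into positive and negative parts. It follows that the two fields agree in law on $[-1,1]$ once a smooth Gaussian field is added to each.

In both geometries, therefore, the error is the Taylor remainder of a smooth field. It changes $Z$ by at most $\Pi|a|^{2+h+c}$, outside an event of probability smaller than any power of $z$. Finally, a level $\pm\Pi\varepsilon|a|^{2+h}$ over $O(\ell)$ octaves is removed by a shift (9) of norm $o(1)$. Equations (10) and (2) give (18).

*Upper bound.* Let $n=\ell^2$. By (14) we may assume that $\varphi(-n)\le\varphi(0)$, and also that (6) holds on $[-n,0]$. Normalize $\max_{[-n,0]}\varphi=1$. Integrating $d\dot\varphi=\varphi\,dB$ by parts over intervals of length $1/\Pi$ gives $|\dot\varphi|\le\Pi$. If $\xi<-z$, both end values of $\varphi$ are therefore at most $\Pi/z$.

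Let $\varphi_1$ be the affine function with these end values, and put $\psi=\varphi-\varphi_1$. Since $\varphi$ is $Q$-orthogonal to $\psi$, we have $|Q(\psi)|=|Q(\varphi_1,\psi)|\le\Pi/z$. The inequality $A[a\psi]\ge0$ and (7) give

$$\int_{-n}^0M(a\varphi,dt)\ge-\Pi a^2/z,\qquad|a|\le\tfrac12.$$

Call $T\in(0,n)$ admissible if $\varphi(-T)\ge\rho/2$ and $\varphi\le\rho$ on $[-n,-T]$. The admissible $T$ form a set of measure at least $\rho/\Pi$. For each of them $J\le\Pi/(\rho z)$. Estimating the contribution of $[-n,-T]$ by (6), we find

$$q_*a^3+\int_{-T}^0N(a\varphi,dt)\ge-\Pi a^2/z-\Pi\rho|a|^{2+h},\qquad z^{-1/h}\le|a|\le\tfrac12,\tag{19}$$

where $q_*=\frac16\int_{-n}^0\varphi^3dB_3$.

Fix $T$, apply (13), and condition on the past and on $B$. This fixes $\varphi$, and we use (8). We may assume that all $\zeta'_j\le n+j$.

For $h>1$, taking $a=\pm z^{-1/h}$ in (19) gives $|q_*|\le\Pi z^{-(1-1/h)}$. Given the octaves $j\ge1$ of $V'$, the variable $q_*$ is Gaussian with variance at least $1/\Pi$. This condition thus has probability at most $\Pi z^{-(1-1/h)}$.

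In case (a), (19) also forces the event (18), with lower limit $z^{-1/h}/\rho$. Indeed, in that range every term other than $Z$ is at most $\Pi\rho^c|a|^{2+h}$. This event involves only the octaves $j\ge1$. In all cases, then, (19) has conditional probability at most $z^{-\gamma+o(1)}$. Integrating over $T$,

$$\mathrm{Prob}(\xi<-z)\le z^{-1-\gamma+o(1)}\,t_z+O(z^{-10}),$$

where $t_z$ is the mean time that the diffusion $d\xi=-\xi^2dt+dB$ spends below $-z$ before it explodes. This is at most the mean explosion time from $-z$:

$$t_z\le2\int_{-\infty}^{-z}dx\int_x^\infty e^{2(x^3-y^3)/3}dy\le C/z.$$

This proves the upper bound in (17).

*Lower bound.* We use (13) with $T=C_0\log\ell$, where $C_0$ is large. The letter $L$ denotes powers of $T$, so that $e^{-L}=z^{-o(1)}$. We construct a subset of $S$ by choosing the initial profile, then $B$, then $V'$, and finally making a shift.

(i) We require that $\Phi_{-T}$ obey (16) with a fixed $K\ge1$ that also bounds $|\xi_{-T}|$ and $|q|$. This has a fixed positive probability.

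(ii) Let $\Omega=K+2$. On $[-T,-1]$ we require $|B-\Omega^2(t+T)|\le\frac12$, which has probability at least $e^{-CT}$. The Riccati equation then gives $|\xi_t|\le\Omega+\frac32$, and $\xi_t\ge1$ for $t\ge-T+2\Omega$.

On $[-1,0]$ write $dB=-p\,dt+d\beta$, with $p$ standard normal and $\beta$ an independent Brownian bridge. Let $\psi$ minimize $Q$ subject to $\psi(-1)=1$ and $\psi(0)=0$, and put $\lambda=Q(\psi)$. For $\beta=0$ we have $\lambda=\xi_{-1}+\sqrt p\cot\sqrt p$.

Fix $p_*<\pi^2$ with $\sqrt{p_*}\cot\sqrt{p_*}<-\Omega-3$. We require $\sup|\beta|$ to be less than a small constant. Then $Q$ is uniformly coercive on $H^1_0[-1,0]$ for $0\le p\le p_*$, and $\lambda$ is a Lipschitz function of $p$ that changes sign in this range. So $c_1/z\le\lambda\le2c_1/z$ with probability at least $c/z$.

Normalize $\varphi(-1)=1$. The Wronskian of $\varphi$ and $\psi$ on $[-1,0]$ gives $\varphi(0)=\lambda/|\dot\psi(0)|$. Also $\dot\varphi(0)=\dot\psi(0)+O(\lambda)$, and $-\dot\psi(0)$ is bounded above and below by positive constants. For small $c_1$ we get $\xi_0<-z$ and $J\ge c/z$.

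On $[-T,-1]$ we have $\psi=\varphi$, so $\|\psi\|\le C$ and $\psi(-T)\le Ce^{-T}$. Applying (15) on $[-T,-1]$, where $\varphi$ grows exponentially, gives

$$Q(a\psi+\chi)\ge\lambda a^2+c\|\chi\|^2\qquad\text{if }\chi(-1)=\chi(0)=0.$$

(iii) Put $a_0=\rho z^{-1/h}$. In case (b) we require $\zeta_j'\le C+j$ for $j\ge1$.

In case (a) we need persistence together with moderate noise at large scales. Start from the event (18) with lower limit $a_0$. Discarding at most half of its probability, we may assume that all $\zeta'_j\le\ell+j$ and that $\sum_{j\le4\sqrt\ell}\zeta_j'^2\le C\ell$. By the pigeonhole principle, some integer $m\in[2\sqrt\ell,3\sqrt\ell]$ satisfies $\sum_j2^{-c|j-m|}\zeta_j'\le C\ell^{1/4}$.

Apply (5) to the octaves $j\le m$ when $i(a)\ge m$, and to the octaves $j>m$ otherwise. This gives

$$\sum_{j>m}Z_j(a)\ge-\big(\ell^{-1}+L\ell^{1/4}2^{-c|i(a)-m|}\big)|a|^{2+h},\qquad a_0\le|a|\le c.\tag{20}$$

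So for some fixed $m$, the event that (20) holds and $\zeta'_j\le\ell+j$ for all $j>m$ has probability at least $z^{-\theta/h-o(1)}$. It involves only the octaves $j>m$. We keep this event and independently require $\zeta'_j\le C$ for $1\le j\le m$, at a cost of at most $2^{-m}=z^{-o(1)}$.

It remains to choose the octave $j=0$. For $h<1$ we require $\zeta'_0\le C$. For $h>1$ we require $\zeta_0'\le L$ and

$$|q_*|\le z^{-(1-1/h)}/\ell,\qquad q_*=q\,\psi(-T)^3+\tfrac16\int_{-T}^0\psi^3dB_3.$$

To estimate the probability, regress $V_0'$ on its contribution to $q_*$, a Gaussian variable with variance of order one. This variable must fall in a prescribed interval within distance $L$ of the origin. The independent remainder has $\zeta$-norm at most $C$ with probability at least $1/2$. The probability is therefore at least $z^{-(1-1/h)-o(1)}$. By Young's inequality, $|q_*a^3|\le(a^2/z+|a|^{2+h})/\ell$.

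Altogether, step (iii) has probability at least $z^{-\gamma-o(1)}$. In case (a) the octaves $j>m$ are suppressed by a factor $2^{-cm}$, which beats any power of $\ell$. So in both cases

$$|U_y|\le L\,\delta(y)\log(e+|y|),\qquad |M_{yy}|\le L|y|^{h'}\quad(|y|\le1).$$

(iv) Let $\Lambda$ be a large power of $T$; the factors $L$ below do not depend on it. In case (a), put $\pi_j=1_{j\le m}+\ell^{1/4}2^{-c|j-m|}+1/\ell$ and make the shift (9) with $p_j=\Lambda\pi_j$ for $j\le C\ell$. In case (b), put $\pi_j=1$ and use only $p_0=\Lambda$. The squared norm of the shift is at most $CT\Lambda^2\sqrt\ell=o(\ell)$. By (10), the conditional probability is still at least $z^{-\gamma-o(1)}$.

We check that the shifted noise belongs to $S$. Suppose that $A[\eta]<0$. By (16), $\Phi_{-T}(\eta(-T))\ge-K\int\delta(\eta)|\dot\eta|dt$. The unshifted noise term equals $-\int U_y(\eta,t)\dot\eta\,dt$. Hence

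$$0>A[\eta]\ge\int\Big[\tfrac14\dot\eta^2-L\,\delta(\eta)^2\log^2(e+|\eta|)+c\Lambda\,\delta(\eta)^4\Big]dt.$$

Dropping the last term and using $\sup|\eta|^2\le T\int\dot\eta^2$, we get $\sup|\eta|\le L$. Restoring the term, we get $\|\eta\|\le L/\sqrt\Lambda$.

Write $\eta=a\psi+\chi$ with $a=\eta(-1)$. By (7), replacing $\eta$ by $a\psi$ in $\int M(\eta,dt)$ and in $q\eta(-T)^3$ costs at most a small multiple of $\|\chi\|^2$ plus $L|a|^{2+2h'}$. The last term of $N$ in (8) also contributes at most $L|a|^{2+2h'}$.

For $|a|\ge a_0$, the remainder in (16) contributes at most $|a|^{2+h}/\ell$ plus a small multiple of $\|\chi\|^2$, because $\psi(-T)\le C\ell^{-C_0}$. For $|a|<a_0$, all error terms in $a$ are $o(a^2/z)$, by (5) and (16). With (5) and (20) we obtain

$$A[\eta]\ge\tfrac14\lambda a^2+c\|\chi\|^2-L\,\pi_{i(a)}|a|^{2+h}1_{|a|\ge a_0}+\int F(\eta)\,dt.\tag{21}$$

Let $c_2$ be a small constant. If $\|\chi\|\ge c_2|a|$, the second term dominates the third, since $\pi_{i(a)}|a|^h\le C|a|^{h/2}$ and $\Lambda$ is large. Otherwise $|\eta|$ is comparable to $|a|$ on $[-2,-1]$, and the fourth term dominates the third by (9). In both cases $A[\eta]\ge0$, a contradiction.

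The weight $J$ contributes $c/z$, step (ii) contributes $z^{-1-o(1)}$, and steps (iii) and (iv) contribute $z^{-\gamma-o(1)}$. This proves (17).

*The density.* For a smooth $v\ge0$ with compact support, (13) bounds $\langle v(\xi)\rangle$ by $E[v(\xi_0)J]$, taken over paths that do not explode. Apply Itô's formula and let $T\to0$; the condition $\langle|\xi|\rangle<\infty$ justifies the limit. We get $\langle\frac12v''-\xi^2v'+\xi v\rangle\ge0$. In the sense of distributions,

$$j'(x)+xw(x)\ge0,\qquad j=\tfrac12w'+x^2w.$$

This is the sign condition on the dissipation that appears in [1,3]. It shows that $j$ has locally bounded variation, so $w$ is continuous. It also shows that $j$ is nondecreasing for $x<0$.

A smooth average of $j$ over $[-2z,-z]$ is $O(z\,\mathrm{Prob}(\xi<-z))$. By (17) and monotonicity, $j(-\infty)=0$ and $0\le j(-z)\le z^{-1-\gamma+o(1)}$. Since $w$ is integrable,

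$$w(x)=2\int_{-\infty}^xe^{2(y^3-x^3)/3}j(y)\,dy,$$

so $c\,j(-z-1)\le z^2w(-z)\le j(-z)$ for large $z$. The right inequality gives $j(-z)\ge z\,\mathrm{Prob}(\xi<-z)$. Hence $j(-z)=z^{-1-\gamma+o(1)}$, and (3) follows.

**4.** *Values of the exponent.* The bounds (5) and the shifts (9) apply to $I$, with octaves $j\in\mathbb Z$. Let $E(\tau)$ be minus the logarithm of the probability in (2). Require each $\zeta_j$ to be at most a constant plus the distance of $j$ from the relevant range of octaves. A shift with constant $p_j$ then gives $E(\tau)\le C\tau$ for $\tau\ge1$.

Take $n/2\le m\le2n$. Consider two ranges of $\log|a|$, of lengths $n-C_1\log n$ and $m-C_1\log m$, separated by a gap $C_1\log\frac{nm}{n+m}$. Split $I$ into two independent parts at the wavenumber corresponding to the middle of the gap. For large $C_1$, (5) shows that each part is below $|a|^{2+h}/n$ on the other part's range, except with probability $Ce^{-cn^2}$. By (10), a change of level by $2|a|^{2+h}/n$ changes $E$ by $O(1)$. Therefore $\tilde E(n)=E(n-C_1\log n)$ obeys

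$$\tilde E(n+m)\ge\tilde E(n)+\tilde E(m)-C.$$

Superadditivity for $n/2\le m\le2n$ suffices for $\tilde E(n)/n$ to converge [13]. This proves that the limit (2) exists.

To bound $\theta$, we adapt to the two-sided problem the comparison methods used for one-sided exponents in [9,14]. Let $e(\tau)$ and $o(\tau)$ be the even and odd parts of $I(a)/|a|^{2+h}$ at $a=\exp\tau$. They are independent and stationary, and the event in (2) is $e\ge|o|$ on $[0,\tau]$. The Mellin transforms of the cosine and sine give their spectral densities, up to a common factor:

$$S_{e,o}(\omega)=\frac{|\Gamma(d+i\omega)|^{-2}}{\cosh\pi\omega\mp\cos\pi H},\qquad d=3+h.\tag{22}$$

Increasing $d$ amounts to convolving both processes with the density of the logarithm of a beta variable. Omitting the $\Gamma$ factor, which we call $d=\infty$, corresponds to the logarithm of a gamma variable. These kernels are positive and have exponential tails. They preserve $e\ge|o|$ on $[\sqrt\tau,\tau-\sqrt\tau]$, up to an error $1/\tau$ and a superexponentially rare event. The error is removed by (10). So passing from $d=3-H$ to $3+h$, and then to $\infty$, cannot increase the exponent.

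For $d=3-H$, (22) describes once-integrated fractional Brownian motion of index $1-H$. Molchan [15] proved that this process stays below $1$ on $[-R,R]$ with probability $R^{-H+o(1)}$. Changing the sign and shifting by a multiple of $G_0$ gives $\theta\le H$.

For the lower bounds we take $d=\infty$. The covariances of $e$ and $o$ are then $\sinh((1-H)\tau)/\sinh\tau$ and $\sinh(H\tau)/\sinh\tau$. We use two known one-sided exponents. The correlation $1/\cosh r\tau$ has exponent $3r/8$ [16]. The correlation $C_r=\frac12(3e^{-r\tau}-e^{-3r\tau})$, which comes from integrated Brownian motion, has exponent $r/2$ [8].

Let $H\ge1/2$, so that $S_o\ge S_e$. By Anderson's inequality, replacing $o$ with an independent copy $e'$ of $e$ increases the probability. The processes $e\pm e'$ are independent, so $\theta$ is at least twice the one-sided exponent of $e$. Put $\nu=1-H$ and $r^2=(1-\nu^2)/3$. Then

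$$\sinh\nu\tau\,\cosh r\tau\le\nu\sinh\tau,\qquad\tau\ge0.$$

Indeed, the ratios of the Taylor coefficients are $[(r+\nu)^{2n+1}-(r-\nu)^{2n+1}]/2\nu$. Since $r\ge\nu$, they form a log-concave sequence, and its first two terms equal $1$. Slepian's inequality now gives $\theta\ge3r/4$. This is the last bound in (4), and it exceeds $H/2$ for $H<6/7$.

Let $H\le1/2$. By (22), the maximal correlation between the processes $e+o$ and $e-o$ is $\cos\pi H$. Gaussian hypercontractivity gives $\theta\ge2\theta_1/(1+\cos\pi H)$, where $\theta_1$ is their common one-sided exponent. Their covariance is $C_*(\tau)=\cosh\nu\tau/\cosh(\tau/2)$, now with $\nu=\frac12-H$. The functions $\mu=-C_*'/C_*$ and $\mu_r=-C_r'/C_r$ vanish at $0$ and obey

$$\mu'=H(1-H)-\mu\big(\tfrac12\tanh\tfrac\tau2+\nu\tanh\nu\tau\big)\ge(1-H)(H-\mu),\qquad \mu_r'=(r-\mu_r)(3r-\mu_r).$$

Take $r=\min\big(H,\sqrt{H(1-H)/3}\big)$. Then $(r-x)(3r-x)\le(1-H)(H-x)$ on $[0,r]$, so $\mu\ge\mu_r$ and $C_*\le C_r$. Slepian's inequality gives

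$$\theta\ge\frac{r}{2\cos^2(\pi H/2)}.$$

For $H\le1/4$ we have $r=H$, and this bound exceeds $H/2$. On $[\frac14,\frac12]$ the function $\sqrt{(1-H)/3H}-\cos^2(\pi H/2)$ is convex. At $H=2/5$ its value exceeds $0.05$ and its slope lies between $0$ and $0.03$, so it is positive on the whole interval. This completes the proof of (4).

For the force spectrum $k^{-4}$, that is $h=1/2$, (4) gives

$$15/4\le\alpha\le4.$$

Here the two halves of $I$ are independent, so $\alpha=3+4\theta_*$, where $\theta_*$ is the one-sided persistence exponent of twice-integrated Brownian motion. The published approximation $\theta_*\approx0.2202$ [17] corresponds to $\alpha\approx3.88$.

**5.** *Conclusions.* We have derived the tail exponent, and with it the parameter $b=(\alpha-1)/2$ of [7], directly from the Burgers equation. For the smooth forces of class (b), $b=5/4$ in both the periodic and the infinite system. Neither $b\le1$ nor the fitted value $1.19$ describes the asymptotic tail of these steady states.

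The $7/2$ law is nevertheless not universal among differentiable Gaussian forces. It holds for spectra steeper than $k^{-7}$, and it fails for power-law spectra slightly shallower than $k^{-7}$. Between $k^{-7}$ and $k^{-3}$ the exponent is given by (3).

Some questions remain open. We have not treated $h=1$ or the exact threshold $h=2$, and we have not determined the factor $z^{o(1)}$. For $6/7\le h\le8/7$, $h\ne1$, formula (3) holds, but the bounds (4) give only $3.43<\alpha\le4$. We expect that $\alpha>7/2$ in this range as well.

**References**

[1] A. Polyakov, Phys. Rev. E **52** (1995) 6183; S. Boldyrev, Phys. Rev. E **55** (1997) 6907.

[2] W. E, K. Khanin, A. Mazel, & Ya. Sinai, Phys. Rev. Lett. **78** (1997) 1904; Ann. of Math. **151** (2000) 877.

[3] W. E & E. Vanden Eijnden, Comm. Pure Appl. Math. **53** (2000) 852.

[4] J. Bec & U. Frisch, Phys. Rev. E **61** (2000) 1395; J. Bec, Phys. Rev. Lett. **87** (2001) 104501.

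[5] J. Bec & K. Khanin, Phys. Rep. **447** (2007) 1.

[6] R. H. Kraichnan, Phys. Fluids **11** (1999) 3738.

[7] S. Boldyrev, T. Linde, & A. Polyakov, Phys. Rev. Lett. **93** (2004) 184503; nlin/0305014.

[8] Ya. G. Sinai, Commun. Math. Phys. **148** (1992) 601; Theor. Math. Phys. **90** (1992) 219.

[9] F. Aurzada & S. Dereich, Ann. Inst. H. Poincaré Probab. Statist. **49** (2013) 236.

[10] H. Kunita, *Stochastic Flows and Stochastic Differential Equations* (Cambridge University Press, 1990), Ch. 4.

[11] A. V. Shaposhnikov, Proc. Edinburgh Math. Soc. **59** (2016) 1019.

[12] A. Dunlap, C. Graham, & L. Ryzhik, Commun. Math. Phys. **382** (2021) 875.

[13] N. G. de Bruijn & P. Erdős, Indag. Math. **14** (1952) 152.

[14] G. Molchan, arXiv:1203.2446; arXiv:2509.10265.

[15] G. Molchan, J. Stat. Phys. **167** (2017) 1546; arXiv:1611.02521.

[16] M. Poplavskyi & G. Schehr, Phys. Rev. Lett. **121** (2018) 150601; W. FitzGerald, R. Tribe, & O. Zaboronski, Ann. Probab. **50** (2022) 2409.

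[17] A. J. Bray, S. N. Majumdar, & G. Schehr, Adv. Phys. **62** (2013) 225.
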